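\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\def\R{\mathbb R}
\def\eb{\varepsilon}
\def\divv{\operatorname{div}}
\def\dist{\operatorname{dist}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Variational problems of $(p,q)$-growth]{Variational problems of $(p,q)$-growth with Dirichlet boundary conditions: localization, global Lipschitz regularity, and sharp exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the minimizers of scalar convex functionals of $(p,q)$-growth in a bounded, not necessarily convex, $C^{1,\alpha}$ domain of $\R^n$ with arbitrary $C^{1,\alpha}$ Dirichlet data. For $(p,q)$-elliptic integrands, we prove Lipschitz regularity up to the boundary under the dimension-free condition $q<(1+\alpha)p$. For integrands which do not degenerate along rays, including the usual anisotropic ones, we find the exact threshold: regularity holds if $\min\{q,n-1\}(1/p-1/q)<\alpha$ and may fail under the opposite strict inequality.
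\end{abstract}

\subjclass[2020]{49N60, 35J25, 35J62, 35B65}
\keywords{$(p,q)$-growth, boundary regularity, Lipschitz minimizers, nonlinear localization}
\maketitle
\tableofcontents

\section{Introduction}\label{s0}
We consider the variational problem
\begin{equation}\label{0.min}
J(u):=\int_\Omega F(\nabla u)\,dx\to\min,\qquad u\in g+W^{1,p}_0(\Omega),
\end{equation}
in a bounded domain $\Omega\subset\R^n$, $n\ge2$, of class $C^{1,\alpha}$, $0<\alpha\le1$. Here $u$ is a scalar function, $g\in C^{1,\alpha}(\R^n)$ is given, and $F:\R^n\to\R$ is convex and satisfies
\begin{equation}\label{0.gr}
\nu|z|^p-L\le F(z)\le L(1+|z|^q),\qquad 1<p\le q<\infty,
\end{equation}
with positive constants $\nu$ and $L$. We also impose one of the following two conditions. The first is the standard $(p,q)$-ellipticity, required at infinity only:
\begin{equation}\tag{E}\label{E}
\nu|z|^{p-2}I\le F''(z)\le L|z|^{q-2}I\quad\text{for }|z|\ge L,
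\end{equation}
where $F$ is $C^2$ in this region. The second requires no smoothness and concerns only the behaviour along rays: for every $M$ there are $c,t_0>0$ such that, for all $|a|\le M$ and $|e|=1$,
\begin{equation}\tag{R}\label{R}
t\mapsto t^{-c}\frac d{dt}F(a+te)\quad\text{is non-decreasing for }t\ge t_0.
\end{equation}
The model examples are
$$
F(z)=|z|^p+|z_n|^q\qquad\text{and}\qquad F(z)=\sum_{i=1}^n|z_i|^{p_i},\quad p\le p_i\le q.
$$
Both satisfy \eqref{R}, as does every finite sum of powers of seminorms, with exponents greater than one, which obeys \eqref{0.gr}.

The interior theory of such functionals goes back to Marcellini \cite{Mar89,Mar91}. In the elliptic case with $p\ge2$, minimizers are locally Lipschitz if $q/p<1+2/n$, and Bella and Sch\"affner \cite{BS20} relaxed this to $q/p<1+\min\{1,2/(n-1)\}$. Some restriction is necessary \cite{Gia87,Mar91}. The sharp condition for local boundedness is $1/p-1/q\le1/(n-1)$, see \cite{HS21}.

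Much less is known at the boundary. The Lipschitz results known to us need one of the following additional hypotheses.
\begin{itemize}
\item The domain is convex and the data are special. They satisfy the bounded slope condition in \cite{Sta63,Cel01,BB16}. They vanish in \cite{BDMS22,DP23}, which deal with systems of radial structure; see also \cite{Str26} for the parabolic case.
\item The integrand depends on $|z|$ only \cite{BMSV18}.
\item The domain and the data are $C^2$, \eqref{E} holds and $q\le p+1$. Then the classical barriers apply, see \cite{Ser69} and \cite[Chapter 14]{GT}.
\end{itemize}
For general integrands in general domains, global higher integrability of the gradient is available \cite{Koch21}. To the best of our knowledge, it has remained open whether the Lipschitz theory extends up to the boundary of a general smooth domain with general smooth data, even in Marcellini's original range of exponents. Our main result answers this question for problem \eqref{0.min}.

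\begin{theorem}\label{Th0.main}
Let $F$ be convex and satisfy \eqref{0.gr}. Assume that either

{\rm(i)} condition \eqref{E} holds and $q<(1+\alpha)p$, or

{\rm(ii)} condition \eqref{R} holds and
\begin{equation}\label{0.sharp}
\min\{q,n-1\}\left(\frac1p-\frac1q\right)<\alpha.
\end{equation}
Then every minimizer of \eqref{0.min} belongs to $W^{1,\infty}(\Omega)$.
\end{theorem}

Inequality \eqref{0.sharp} means that $q<(1+\alpha)p$ or $(n-1)(1/p-1/q)<\alpha$. For smooth domains and data, case (i) reads $q<2p$ in every dimension. This contains the ranges of \cite{Mar91,BS20} quoted above as well as the range $q\le p+1$. The threshold in case (ii) is exact.

\begin{theorem}\label{Th0.cex}
Let $1<p<q$, $0<\alpha\le1$ and $\min\{q,n-1\}(1/p-1/q)>\alpha$. Then there exist a convex $F$ satisfying \eqref{0.gr} and \eqref{R}, a bounded $C^{1,\alpha}$ domain (of class $C^\infty$ if $\alpha=1$) and $g\in C^\infty(\R^n)$ such that no minimizer of \eqref{0.min} is Lipschitz.
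\end{theorem}

Our splitting into tangential and normal directions follows the nonlinear localization technique for the Brinkman--Forchheimer equations, see Kalantarov and Zelik \cite{KZ12} and especially Stone and Zelik \cite{SZ22}. There, one applies only tangential operations near the boundary, since they respect both the Dirichlet condition and the monotonicity of the nonlinearity. The equation supplies a much weaker integral estimate in the remaining direction, and an anisotropic interpolation of the two yields an $L^\infty$ bound.

In our setting the Hessian of $F$ is too degenerate to differentiate the equation. We therefore replace tangential derivatives by finite displacements and use convexity inequalities; convexity also appears in the proof of the energy identity in \cite{SZ22}. The integral estimate is an $L^1$ bound in a thin slab with an exponential weight, as in Saint-Venant's principle \cite{Tou65}. The gain over the classical barriers has a simple source: the anisotropy felt at the slope $m$ is that of the level sets of $F$, at most $m^{1-p/q}$, and not the ellipticity ratio $m^{q-p}$. We also borrow the Hilbert--Haar comparison with translates and dilates, and the notion of energy release rate from fracture mechanics.

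In \S\ref{s1} we reduce Theorem \ref{Th0.main} to an estimate at one boundary point of a model problem. The localization estimate is proved in \S\ref{s2}. It is applied to case (i) in \S\ref{s3} and to case (ii) in \S\ref{s4}. Theorem \ref{Th0.cex} is proved in \S\ref{s5}.

\section{The model problem}\label{s1}
In this section, we approximate the integrand and construct a barrier. We call $F$ \emph{regular} if it is $C^\infty$ and its Hessian lies between two positive multiples of the identity. No estimate below depends on these multiples. For a regular $F$, we use the following classical facts about the equation
\begin{equation}\label{1.eq}
\divv F'(\nabla u)=0,
\end{equation}
see \cite{GG84,Lie88,GT}. In a bounded $C^{1,\alpha}$ domain with $C^{1,\alpha}$ Dirichlet data it has a unique solution, which minimizes the energy, is smooth inside and is $C^1$ up to the boundary. Its first derivatives obey the maximum principle. Weak sub- and supersolutions obey the comparison principle, and the maximum of finitely many weak subsolutions is a weak subsolution.

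The letters $c$ and $C$ stand for positive constants which depend only on the \emph{data}: $n,p,q,\alpha,\Omega$, $\|g\|_{C^{1,\alpha}}$ and the constants in \eqref{0.gr} and in \eqref{E} or \eqref{R}.

\begin{proposition}\label{Prop1.apr}
Let the exponents be as in Theorem \ref{Th0.main}. There are numbers $C_0<R_0$, depending only on the data, with the following property. If $F$ is regular and satisfies \eqref{0.gr} and, respectively, \eqref{E} or \eqref{R} in the ball $|z|\le R_0$, then the solution of \eqref{1.eq} with boundary values $g$ satisfies $|\nabla u|\le C_0$ in $\Omega$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Th0.main}, assuming Proposition \ref{Prop1.apr}]
Let $\bar F$ be the supremum of the affine functions which support $F$ at the points of the ball $|z|\le R_0+1$. It is convex and globally Lipschitz, $\bar F\le F$, and $\bar F=F$ in this ball. Put $F_j:=\bar F*\varrho_{1/j}+|z|^2/j$, where $\varrho_{1/j}$ is a standard mollifier. These integrands are regular. For large $j$ they satisfy our assumptions in the ball $|z|\le R_0$, with slightly worse constants which are independent of $j$ and $R_0$. We take $R_0$ corresponding to these constants.

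The solutions $u_j$ satisfy $|\nabla u_j|\le C_0$, so a subsequence converges uniformly to some $u$ with $|\nabla u|\le C_0$. By lower semicontinuity,
$$
J(u)=\int_\Omega\bar F(\nabla u)\,dx\le\int_\Omega\bar F(\nabla v)\,dx
$$
for all $v\in g+C_0^\infty(\Omega)$. Since $\bar F$ is Lipschitz, this extends to $v\in g+W_0^{1,p}(\Omega)$. Since $\bar F\le F$, the function $u$ is a minimizer of \eqref{0.min}.

If $\tilde u$ is another minimizer, then $F$ is affine on the segment $[\nabla u,\nabla\tilde u]$ almost everywhere. Hence $F(\nabla\tilde u)\le F(\nabla u)+C|\nabla\tilde u-\nabla u|$, and $\nabla\tilde u$ is bounded by \eqref{0.gr}.
\end{proof}

From now on and until \S\ref{s5}, $F$ is regular. The quantitative assumptions on $F$ will be used only at arguments bounded in terms of the data. This bound, enlarged to exceed $C_0$, defines $R_0$, and we do not mention it again.

By the maximum principle, it suffices to estimate the normal derivative of $u$ on $\partial\Omega$. Replacing $u$, $g$, $F(z)$ by $-u$, $-g$, $F(-z)$, we see that an upper bound is enough. Fix a boundary point and choose coordinates $x=(x',x_n)$ in which it is the origin and $e_n$ is the inner normal. Let $a:=\nabla g(0)$. We subtract $g(0)+a\cdot x$ from $u$ and $g$ and replace $F(z)$ by $F(a+z)-F(a)-F'(a)\cdot z$. Then
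$$
F\ge F(0)=0,\qquad F(z)\le C(1+|z|^q),
$$
and the function $f(t):=F(te_n)$ satisfies, for large $t$,
\begin{equation}\label{1.f}
ct^p\le f(t)\le tf'(t)\le Ct^q.
\end{equation}
Condition \eqref{E} persists for large $|z|$, and condition \eqref{R} gives, for large $t$,
\begin{equation}\label{1.R}
f'((1+b)t)-f'(t)\ge c\,b\,f'(t),\qquad 0<b\le1.
\end{equation}

There is a constant $\Lambda>1$ such that $|x_n|+|g(x)|\le(\Lambda-1)|x|^{1+\alpha}$ on $\partial\Omega$. Set
$$
\psi(x):=x_n+\Lambda|x|^{1+\alpha},\qquad D:=\{\psi<0\},\qquad R:=2+\operatorname{diam}\Omega.
$$
The set $D$ is a convex $C^{1,\alpha}$ domain contained in $B_1$. We have $\psi\ge|x|^{1+\alpha}$ on $\partial\Omega$, and $D$ contains points outside $\Omega$, so $D\cap\Omega=\emptyset$. For $H>0$, let $W_H$ solve \eqref{1.eq} in $G:=B_R\setminus\bar D$ with
$$
W_H\big|_{\partial D}=0,\qquad W_H\big|_{\partial B_R}=H.
$$
We extend it by $0$ to $D$ and by $H$ outside $B_R$. Since $0\le W_H\le H$ and $F'(z)\cdot z\ge0$, the extension is a weak subsolution in $B_R$ and a weak supersolution in $\R^n\setminus\bar D$. Comparison with affine functions gives
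\begin{equation}\label{1.low}
W_H(x)\ge\frac H{2R}\dist(x,D),\qquad W_H(x)\ge H\,\frac{|x|-1}{R-1},\qquad x\in B_R.
\end{equation}
As $\dist(x,D)\ge c\psi(x)$ in $B_R$, we may fix $H\ge1$, depending only on the data, such that $W:=W_H\ge g$ on $\partial\Omega$. Then $u\le W$ in $\Omega$. Thus, Proposition \ref{Prop1.apr} follows once we prove that
\begin{equation}\label{1.goal}
\liminf_{t\to0+}\frac{W(te_n)}t\le C.
\end{equation}

We will work in the cylinders $Q(\ell,\delta):=\{|x'|\le\ell,\ |x_n|\le\delta\}$ and use the notation
$$
h=h(\ell):=16\Lambda\ell^{1+\alpha},\qquad \delta_*:=(4\Lambda)^{-1/\alpha}.
$$
The inequality $|x|^{1+\alpha}\le2|x'|^{1+\alpha}+2|x_n|^{1+\alpha}$ shows that
\begin{equation}\label{1.D}
\{|x'|\le2\ell,\ -\delta_*\le x_n\le-h(\ell)\}\subset\bar D.
\end{equation}

\section{The localization estimate}\label{s2}
This section contains the key estimate of the paper. It turns a bound for $W$ in a thin cylinder into a bound in a much thinner one, at the price of a larger slope. We start with a substitute for an upper bound on the tangential second derivatives of $F$. Let
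$$
B_t(\xi):=F(te_n+\xi)-F(te_n)-F'(te_n)\cdot\xi\ge0.
$$

\begin{lemma}\label{Lem2.B}
There is $C_1\ge1$ such that, for $t\ge0$, $r\ge1$ and $|\xi|\le r$,
\begin{equation}\label{2.B}
B_t(\xi)\le C_1\big(f(2t)+r^q\big)\frac{|\xi|}r.
\end{equation}
\end{lemma}
\begin{proof}
If $|\xi|=r$, then convexity gives
\begin{multline*}
B_t(\xi)\le B_t(\xi)+B_t(-\xi)\le F(te_n+\xi)+F(te_n-\xi)\le\\\le f(2t)+\tfrac12F(2\xi)+\tfrac12F(-2\xi)\le f(2t)+Cr^q.
\end{multline*}
The general case follows since $B_t$ is convex and $B_t(0)=0$.
\end{proof}

\begin{theorem}\label{Th2.loc}
There is a constant $C_*$ with the following property. Let $1\le m<m'$ and $r,A\ge1$ satisfy
\begin{equation}\label{2.A}
f(2m')+r^q\le Am\big(f'(m')-f'(m)\big).
\end{equation}
Let $\ell\le1/2$, $4h\le\delta\le\delta_*$, where $h=h(\ell)$, and
\begin{equation}\label{2.wide}
r\ell\ge C_*Am\delta\log\frac{A\delta}h.
\end{equation}
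If $W\le m\delta$ in $Q(2\ell,\delta)$, then
\begin{equation}\label{2.res}
W\le m'(\delta'+3h)\quad\text{in }Q(\ell/2,\delta')\quad\text{for all }0<\delta'\le\delta/2.
\end{equation}
\end{theorem}
\begin{proof} The proof has three steps.

{\it Step 1. Tangential displacements.} In $Z:=\{|x'|\le\ell,\ 0\le x_n\le\delta\}$, we define
$$
V(x):=\max\{W(x'+y',x_n-y_n):\ |y'|\le\ell,\ h\le y_n\le2h\}.
$$
By assumption, $0\le V\le m\delta$, and $V=0$ for $x_n=0$ by \eqref{1.D}. The function $V$ is the increasing limit of maxima of finitely many translates of $W$. These maxima are Lipschitz weak subsolutions with the same two properties. It is enough to prove estimate \eqref{2.L1} below for them, so in Step 2 we may treat $V$ as a Lipschitz weak subsolution.

{\it Step 2. The normal direction.} Let $\Delta:=f'(m')-f'(m)$ and define $w=w(x_n)$ by
$$
w(0)=0,\qquad f'(w'(x_n))=f'(m')-\Delta x_n/\delta.
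$$
Then $m\le w'\le m'$, and $\sigma_w:=F'(\nabla w)$ satisfies $\divv\sigma_w=-\Delta/\delta$. Put
$$
\lambda:=\frac{2C_1Am\delta}r,\qquad \eta:=e^{-|x'|/\lambda},\qquad \zeta:=\frac r2\Big(|x'|-\frac\ell2\Big)_+,
$$
and $v:=(V-w-\zeta)_+$. We have $0\le v\le m\delta$. Moreover, $v=0$ on $\partial Z$: on the top because $w(\delta)\ge m\delta$, and on the lateral surface because $r\ell/4\ge m\delta$ by \eqref{2.wide}. The vector $\xi:=\nabla\zeta-v\nabla\eta/\eta$ satisfies
$$
|\xi|\le|\nabla\zeta|+v/\lambda\le r,\qquad \nabla(v\eta)=\eta(\nabla V-\nabla w-\xi)\ \ \text{on }\{v>0\}.
$$
Using the convexity of $F$ twice, we get
\begin{multline*}
F'(\nabla V)\cdot(\nabla V-\nabla w-\xi)\ge F(\nabla V)-F(\nabla w+\xi)\ge\\\ge\sigma_w\cdot(\nabla V-\nabla w-\xi)-B_{w'}(\xi).
\end{multline*}
Testing the inequality $\divv F'(\nabla V)\ge0$ with $v\eta$ and applying \eqref{2.B} and \eqref{2.A}, we obtain
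\begin{multline*}
\frac\Delta\delta\int_Zv\eta\,dx=\int_Z\sigma_w\cdot\nabla(v\eta)\,dx\le\int_{\{v>0\}}\eta B_{w'}(\xi)\,dx\le\\\le\frac{C_1Am\Delta}r\int_Z\eta\Big(|\nabla\zeta|+\frac v\lambda\Big)dx.
\end{multline*}
By the choice of $\lambda$, the term with $v/\lambda$ equals one half of the left-hand side. Since $|\nabla\zeta|\le r/2$ and $\nabla\zeta=0$ for $|x'|<\ell/2$, we conclude that
\begin{equation}\label{2.L1}
\int_Zv\eta\,dx\le CAm\delta^2\ell^{n-1}e^{-\ell/(2\lambda)}.
\end{equation}

{\it Step 3. From the integral bound to the uniform one.} Let $z\in Q(\ell/2,\delta/2)$. If $z_n<-h$, then $W(z)=0$. Otherwise, the set
$$
\{|x'|\le\ell/4,\ z_n+h\le x_n\le z_n+2h\}
$$
lies in $Z$ and has measure $c\ell^{n-1}h$. On it, $V\ge W(z)$, $\zeta=0$, $w\le m'(z_n+2h)$ and $\eta\ge e^{-\ell/(4\lambda)}$. Therefore, \eqref{2.L1} yields
$$
W(z)-m'(z_n+2h)\le CA\Big(\frac\delta h\Big)^2e^{-\ell/(4\lambda)}\,mh.
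$$
By \eqref{2.wide}, the right-hand side is at most $mh$ if $C_*$ is large. This proves \eqref{2.res}.
\end{proof}

\section{The elliptic case}\label{s3}
In this section, we prove \eqref{1.goal} when \eqref{E} holds and $q<(1+\alpha)p$. We apply Theorem \ref{Th2.loc} a bounded number of times, until the cylinder is so small that a classical barrier works. Since $f'$ may have long, almost flat pieces as well as almost vertical ones, the slopes have to be selected with care.

Fix $\eb\in(0,1/q)$, to be taken small in terms of $p,q,\alpha$. Choose $c_2\in(0,p-1)$ and $C_2>q$ such that
$$
\frac{p-1}{p-1-c_2}\cdot\frac{C_2}{C_2-q+1}\le1+\eb.
$$
For a large dyadic number $m$, let $d(m):=\log_2(f'(2m)/f'(m))$. We call $m$ \emph{good} if $d(m)\ge c_2$ and $d(2m)\le C_2$.

\begin{lemma}\label{Lem3.good}
For every large dyadic $\mu$ there is a good $\mu_+\ge\mu$ such that $\mu_+^{p-1}\le Cf'(\mu)^{1+\eb}$.
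\end{lemma}
\begin{proof}
Let $\tilde\mu\ge\mu$ be dyadic and let $d<c_2$ at all dyadic points of $[\mu,\tilde\mu)$. Then $c\tilde\mu^{p-1}\le f'(\tilde\mu)\le f'(\mu)\tilde\mu^{c_2}$. Hence there is a first dyadic $\tilde\mu\ge\mu$ with $d(\tilde\mu)\ge c_2$, and $\tilde\mu^{p-1-c_2}\le Cf'(\mu)$.

If none of $\tilde\mu,2\tilde\mu,\dots,2^{i-1}\tilde\mu$ is good, then successively $d(2\tilde\mu),\dots,d(2^i\tilde\mu)$ all exceed $C_2$. Therefore, $2^{iC_2}\le f'(2^{i+1}\tilde\mu)\le C(2^i\tilde\mu)^{q-1}$. This produces a good $\mu_+\le C\tilde\mu^{C_2/(C_2-q+1)}$ and proves the lemma.
\end{proof}

\begin{proposition}\label{Prop3}
If \eqref{E} holds and $q<(1+\alpha)p$, then \eqref{1.goal} holds.
\end{proposition}
\begin{proof}
Below, $o(1)$ denotes quantities which tend to zero as $m\to\infty$ at a rate determined by the data.

{\it Step 1. One step of the iteration.} For a good $m$ and a number $k$ with $m^{1-p}\le k\le H$, we set
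$$
r:=(mf'(2m))^{1/q},\qquad \ell:=km^\eb/r,\qquad \delta:=k/m,
$$
and assume that
\begin{equation}\label{3.ind}
W\le k\quad\text{in }Q(2\ell,\delta).
\end{equation}
Write $k=m^{-s}$ and $r^q=m^\gamma$. Up to $o(1)$, we have $s\in[0,p-1]$ and $\gamma\in[p,q]$. The number $k_+:=12mh$ equals $m^{-X}$, where
$$
X=(1+\alpha)\Big(s+\frac\gamma q-\eb\Big)-1+o(1).
$$
Since $(1+\alpha)p>q$, for small $\eb$ and large $m$ the ratio $h/\delta=k_+/(12k)$ lies between $m^{-C}$ and $m^{-c}$.

As $m$ is good and $f(4m)\le4mf'(4m)$, condition \eqref{2.A} holds with $m'=2m$ and a constant $A$. Condition \eqref{2.wide} holds for large $m$ because $r\ell=m^\eb\cdot m\delta$. Theorem \ref{Th2.loc} with $\delta'=3h$ now gives
\begin{equation}\label{3.new}
W\le k_+\quad\text{in }Q(\ell/2,3h).
\end{equation}

Apply Lemma \ref{Lem3.good} with $\mu=4m$. Since $f'(4m)\le Cf'(2m)$, we get a good $m_+$ with
\begin{equation}\label{3.m}
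m_+\ge4m,\qquad m_+^{p-1}\le Cm^{(\gamma-1)(1+\eb)}.
\end{equation}
Let $r_+,\ell_+,\delta_+$ correspond to the pair $(m_+,k_+)$. Then $\delta_+\le3h$. Also $r_+/r\ge(m_+/m)^{1/q}\ge(m_+/m)^\eb$, so $\ell_+\le\ell k_+/k\le\ell/4$. Thus, \eqref{3.new} implies \eqref{3.ind} for $(m_+,k_+)$.

{\it Step 2. The iteration stops.} Write $k_+=m_+^{-s_+}$. By \eqref{3.m},
$$
s_+-s\ge\frac{P(s,\gamma)}{\gamma-1}-O(\eb)-o(1),
$$
where
$$
P(s,\gamma):=(p-1)\Big[(1+\alpha)\Big(s+\frac\gamma q\Big)-1\Big]-(\gamma-1)s.
$$
This function is affine and is positive at the vertices of $[0,p-1]\times[p,q]$. Indeed, since $(1+\alpha)p>q$,
\begin{gather*}
P(0,\gamma)\ge(p-1)\Big(\frac{(1+\alpha)p}q-1\Big)>0,\qquad P(p-1,p)>\alpha(p-1)^2,\\
P(p-1,q)=(p-1)\big((1+\alpha)p-q\big)>0
\end{gather*}
for $\gamma\in[p,q]$. (The only non-affine term of $P$ is the product $\gamma s$, so $P$ is affine in each variable separately, which is all we use.) Hence $s_+\ge s+c$ if $\eb$ is small and $m$ is large.

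We start from $k=H$, for which \eqref{3.ind} is trivial, and from a good $m$ which is large but bounded in terms of the data. After a bounded number of steps we reach $s_+>p-1$. At that step, $m\le C$ by \eqref{3.m}, estimate \eqref{3.new} holds and $k_+\le m^{1-p}$.

{\it Step 3. The classical barrier.} With the parameters of this last step, put
$$
\psi_1:=x_n+2\Lambda|x|^{1+\alpha},\qquad \delta_1:=\Lambda(\ell/2)^{1+\alpha},\qquad \mathcal N:=\{\psi>0,\ \psi_1<\delta_1\}.
$$
In $\mathcal N$ we have $\Lambda|x|^{1+\alpha}<\psi_1<\delta_1$ and $|x_n|<\delta_1$. Since $\delta_1\le h\le64\delta_1$, estimate \eqref{3.new} gives $W\le768m\delta_1$ in $\mathcal N$. Hence the function
$$
w:=1024m\Big(\psi_1-\frac{\psi_1^{1+\alpha}}{4\delta_1^\alpha}\Big)
$$
satisfies $w\ge W$ on $\partial\mathcal N$. In $\mathcal N$, we have $1/2\le|\nabla\psi_1|\le2$, $|\nabla^2\psi_1|\le C|x|^{\alpha-1}\le C\psi_1^{\alpha-1}$, and $|\nabla w|$ is comparable to $m$. By \eqref{E},
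$$
\divv F'(\nabla w)\le m\psi_1^{\alpha-1}\big(Cm^{q-2}-c\,\delta_1^{-\alpha}m^{p-2}\big).
$$
Since $\delta_1\le k_+/m\le m^{-p}$ and $q<(1+\alpha)p$, the right-hand side is negative if the initial $m$ was large enough. So $W\le w$ in $\mathcal N$, and \eqref{1.goal} follows.
\end{proof}

\section{The radially non-degenerate case}\label{s4}
We now assume \eqref{R} and \eqref{0.sharp}. No classical barrier is available here, but \eqref{1.R} allows us to apply Theorem \ref{Th2.loc} infinitely many times with summable increments of the slope.

Let $N\ge4$ be a constant depending only on $D$, which is fixed in the proof of Proposition \ref{Prop4.en}. We use slopes $m$ such that
\begin{equation}\label{4.dbl}
f(Nm)\le(2N^2)^{q+1}f\Big(\frac m{2N}\Big).
\end{equation}
For every large $M$, there is such an $m\ge M$ which is bounded in terms of $M$ and the data. Indeed, if \eqref{4.dbl} fails for $m=M(2N^2)^i$, $0\le i<j$, then $(2N^2)^{j(q+1)}\le C(M(2N^2)^j)^q$ by \eqref{1.f}, which bounds $j$.

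Given such an $m$ and a small constant $c_0>0$, we define
\begin{equation}\label{4.par}
r:=m^{p/q},\quad \ell:=\Big(\frac{c_0r}m\Big)^{1/\alpha},\quad \theta:=4^{-2/\alpha},\quad \delta:=\frac{96}\theta h(\ell).
\end{equation}
Then $r^q\le Cf(m)$, $\ell^\alpha\le c_0$ and
\begin{equation}\label{4.thin}
\frac\delta\ell\le\frac{m\delta}{r\ell}=Cc_0.
\end{equation}

\begin{proposition}\label{Prop4.it}
Let $c_0$ be small enough, let $m$ be large and satisfy \eqref{4.dbl}, and let
\begin{equation}\label{4.start}
W\le m\delta\quad\text{in }Q(2\ell,\delta).
\end{equation}
Then the lower limit in \eqref{1.goal} does not exceed $2m$.
\end{proposition}
\begin{proof}
Put $b_j:=2^{-j-3}$, $m_0:=m$ and
$$
m_j':=(1+b_j)m_j,\quad m_{j+1}:=(1+b_j)m_j',\quad \ell_j:=\theta^j\ell,\quad \delta_j:=4^{-j}\theta^j\delta.
$$
All the slopes lie in $[m,2m]$. Moreover, $h_j:=h(\ell_j)=16^{-j}\theta^jh(\ell)$, so $3h_j\le b_j\delta_{j+1}$. We prove by induction that $W\le m_j\delta_j$ in $Q(2\ell_j,\delta_j)$.

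By \eqref{1.R}, $m_j(f'(m_j')-f'(m_j))\ge cb_jf(m)$. By \eqref{4.dbl}, $f(2m_j')+r^q\le Cf(m)$. So \eqref{2.A} holds with $A_j=C2^j$. Next, \eqref{4.thin} gives
$$
\frac{r\ell_j}{m_j\delta_j}\ge\frac{4^j}{Cc_0},\qquad\text{whereas}\qquad A_j\log\frac{A_j\delta_j}{h_j}\le C2^j(j+1).
$$
Hence \eqref{2.wide} holds for all $j$ if $c_0$ is small. Theorem \ref{Th2.loc} yields
$$
W\le m_j'(\delta_{j+1}+3h_j)\le m_{j+1}\delta_{j+1}
$$
in $Q(\ell_j/2,\delta_{j+1})\supset Q(2\ell_{j+1},\delta_{j+1})$. This completes the induction. In particular, $W(\delta_je_n)\le2m\delta_j$ for all $j$.
\end{proof}

It remains to verify \eqref{4.start}. The next proposition does this by comparing energies. If $W$ is too large at one point, then a companion solution is large on a whole tangential disc, and moving the obstacle $D$ slightly would release too much energy.

\begin{proposition}\label{Prop4.en}
Let $c_0$ be small enough, and let $m$ be large and satisfy \eqref{4.dbl}. If \eqref{4.start} fails, then $m^p\ell^{n-1}\le C$.
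\end{proposition}
\begin{proof} Let $x^0\in Q(2\ell,\delta)$ be such that $W(x^0)>m\delta$, and let $U:=W_{2H}$.

{\it Step 1. Spreading in tangential directions.} Let $y\in\bar D$. If $x\in G$, then $2x-y\notin\bar D$ by convexity. So $x\mapsto\frac12U(2x-y)$ is a supersolution in $G$. It is non-negative on $\partial D$ and equals $H$ on $\partial B_R$. By comparison, $U(2x-y)\ge2W(x)$. Taking $x=x^0$ and using \eqref{1.D}, we get
\begin{equation}\label{4.disc}
U\ge2m\delta\quad\text{on the disc }\{|x'-\bar x|\le2\ell,\ x_n=3\delta\},\qquad \bar x:=2(x^0)'.
\end{equation}

{\it Step 2. Dilation.} Let $y_0:=-\delta_*e_n/2\in D$, $\rho_0:=\dist(y_0,\partial D)$, $\tau:=2\delta/\rho_0$ and
$$
U^\tau(x):=(1+\tau)\,U\Big(y_0+\frac{x-y_0}{1+\tau}\Big).
$$
By convexity of $D$, this function vanishes in the $2\delta$-neighbourhood of $D$. As $|\bar x|\le4\ell$ and $h(3\ell)\le\delta$, inclusion \eqref{1.D} shows that
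\begin{equation}\label{4.zero}
U^\tau=0\quad\text{in }\{|x'-\bar x|\le\ell,\ 0\le x_n\le\delta\}.
\end{equation}
For small $c_0$ we have $\tau\le1/4$, and \eqref{4.disc} implies that
$$
U^\tau\ge2m\delta\quad\text{on }\{|x'-\bar x|\le\ell,\ x_n=\delta^*\},\qquad \delta^*:=3\delta+\tau(3\delta+\delta_*/2).
$$
Here $\delta^*\le N\delta$ with $N\ge4$ depending only on $D$. This fixes $N$.

{\it Step 3. A competitor.} Let $\mu:=m/N$. In $Z:=\{|x'-\bar x|\le\ell,\ 0\le x_n\le\delta^*\}$, consider
$$
\varphi(x):=\mu x_n-\frac{m\delta}\ell\big(2|x'-\bar x|-\ell\big)_+.
$$
Then $\varphi\le U^\tau$ on $\partial Z$. Define $V:=\max\{U^\tau,\varphi\}$ in $Z$ and $V:=U^\tau$ elsewhere. Since $Z$ does not meet $D$, the function $V$ vanishes in $D$. Since $\nabla(V-U^\tau)$ has zero integral,
\begin{multline*}
\int_{B_R}\big(F(\nabla V)-F(\nabla U^\tau)\big)dx=\\=\int_{Z\cap\{\varphi>U^\tau\}}\big(B_\mu(\nabla\varphi-\mu e_n)-B_\mu(\nabla U^\tau-\mu e_n)\big)dx.
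\end{multline*}
By Lemma \ref{Lem2.B} and \eqref{4.thin}, the first integrand is at most $Cc_0f(m)$. The second function $B_\mu$ is non-negative. In the set $\{|x'-\bar x|<\ell/2,\ 0<x_n<\delta\}$ we have $\varphi>0=U^\tau$ by \eqref{4.zero}, and there it equals
$$
B_\mu(-\mu e_n)=\mu f'(\mu)-f(\mu)\ge\frac\mu2\big(f'(\mu)-f'(\mu/2)\big)\ge cf(\mu/2)\ge cf(m),
$$
where we used \eqref{1.R} and \eqref{4.dbl}. Thus, for small $c_0$,
\begin{equation}\label{4.gain}
\int_{B_R}F(\nabla V)\,dx\le(1+\tau)^n\mathcal E(2H)-cf(m)\delta\ell^{n-1},
\end{equation}
where $\mathcal E(S):=\int_GF(\nabla W_S)\,dx$ is the minimal energy with the boundary value $S$.

By \eqref{1.low}, $V\ge2H-C\delta>0$ on $\partial B_R$. Truncation from above at this level does not increase the energy, so the left-hand side of \eqref{4.gain} is at least $\mathcal E(2H-C\delta)$. The function $\mathcal E$ is convex and non-negative, and an explicit Lipschitz competitor shows that $\mathcal E\le C$ on $(0,3H]$. Hence $\mathcal E(2H)-\mathcal E(2H-C\delta)\le C\delta$. Together with \eqref{4.gain}, this gives $f(m)\ell^{n-1}\le C$, and \eqref{1.f} completes the proof.
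\end{proof}

\begin{proof}[End of the proof of Proposition \ref{Prop1.apr}]
Case (i) is covered by Proposition \ref{Prop3}. In case (ii), we fix $c_0$ as required in Propositions \ref{Prop4.it} and \ref{Prop4.en}. By \eqref{4.par},
$$
m\delta=c\,m^{1-(1-p/q)(1+\alpha)/\alpha},\qquad m^p\ell^{n-1}=c\,m^{p-(1-p/q)(n-1)/\alpha}.
$$
If $q<(1+\alpha)p$, the first exponent is positive, and \eqref{4.start} holds for large $m$ because $W\le H$. If $(n-1)(1/p-1/q)<\alpha$, the second exponent is positive, and \eqref{4.start} holds for large $m$ by Proposition \ref{Prop4.en}. In both cases, $m$ can be chosen bounded in terms of the data, and Proposition \ref{Prop4.it} gives \eqref{1.goal}.
\end{proof}

\section{The counterexample}\label{s5}
In this section, we prove Theorem \ref{Th0.cex} by constructing a self-similar subsolution which is not Lipschitz at a boundary point. We use the value of the subsolution as an independent variable. The choice of its flux imitates the first integral behind Barenblatt's solution of the porous medium equation.

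Let $p'$ and $q'$ be the conjugate exponents. Under the assumptions of Theorem \ref{Th0.cex}, the numbers
$$
\beta:=1+\alpha,\qquad \kappa:=1-\frac{\alpha p}{q-p},\qquad K:=q(1-\kappa)=p(\beta-\kappa)=\frac{\alpha pq}{q-p}
$$
satisfy $0<\kappa<1$ and $K<n-1$. We fix $\eb>0$ such that $(1+\eb)K<n-1$.

\begin{proof}[Proof of Theorem \ref{Th0.cex}]
{\it Step 1. The integrand.} Let
\begin{equation}\label{5.F}
F(z):=\max_{T\ge0}\big(T^{1/q'}|z'|+T^{1/p'}|z_n|-T\big).
\end{equation}
This function is convex and comparable to $|z'|^q+|z_n|^p$, so \eqref{0.gr} holds. For $z\ne0$, the maximum is attained at the unique $T$ with
\begin{equation}\label{5.T}
\frac{|z'|}{q'T^{1/q}}+\frac{|z_n|}{p'T^{1/p}}=1.
\end{equation}

To check \eqref{R}, put $z=a+te$ and let $\Phi(t,T)$ be the expression in brackets in \eqref{5.F}. It is convex in $t$. Also, $t\partial_t|z'|$ and $t\partial_t|z_n|$ differ from $|z'|$ and $|z_n|$ by at most $|a|$. For large $t$ the maximizing $T$ is large, so by \eqref{5.T} each of $t\Phi_t$, $tT\Phi_{tT}$ and $-T^2\Phi_{TT}$ is comparable to $T$ at the maximum. Therefore,
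$$
\frac{d^2}{dt^2}F(a+te)\ge\frac{\Phi_{tT}^2}{|\Phi_{TT}|}\ge\frac{cT}{t^2}\ge\frac ct\,\frac d{dt}F(a+te)
$$
in the sense of measures, which is \eqref{R}.

{\it Step 2. The subsolution.} For $\rho\ge0$ and $s>0$, let $\xi:=\rho s^{-1/\kappa}$ and
$$
\phi(\rho,s):=s^{1-1/\kappa}\hat\phi(\xi),\qquad
\hat\phi(\xi):=\begin{cases}\kappa(1+\eb),&\xi\le1,\\ \kappa(1+\eb\xi^\kappa)/\xi,&\xi\ge1.\end{cases}
$$
We look for $Y(\rho,s)=s^{\beta/\kappa}y(\xi)$ such that
\begin{equation}\label{5.Y}
Y_s=-\frac{Y_\rho}{q'\phi}+\frac1{p'\phi^{q/p}}.
\end{equation}
Put $\Pi(\xi):=\kappa\hat\phi(\xi)^{-q/p}/p'$. For $\xi\le1$, equation \eqref{5.Y} holds with the constant $y=\Pi(1)/\beta$. For $\xi\ge1$, it reads
$$
\omega(\xi)\,\xi y'=\beta y-\Pi,\qquad \omega(\xi):=1-\frac1{q'(1+\eb\xi^\kappa)}\in\Big(\frac1q,1\Big).
$$
The solution with $y(1)=\Pi(1)/\beta$ is given by
$$
\beta y-\Pi=-E(\xi)\int_1^\xi\frac{\Pi'(t)}{E(t)}\,dt,\qquad E(\xi):=\exp\int_1^\xi\frac{\beta\,dt}{\omega(t)t}.
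$$
We have $\Pi'>0$ for $\xi>1$, so $y\in C^1$ and $y'\le0$. As $\xi\to\infty$, we have $\Pi=O(\xi^{\beta-\kappa})$ and $\Pi'=O(\xi^{\beta-\kappa-1})$, and $E(\xi)\xi^{-\beta}$ has a positive limit. Hence $y(\xi)\xi^{-\beta}\to-b$ for some $b>0$.

Thus, $Y_\rho\le0$, and $Y_s>0$ by \eqref{5.Y}. As $s$ runs over $(0,\infty)$, the function $Y(\rho,s)$ increases from $-b\rho^\beta$ to $\infty$. Consequently, the relation $Y(|x'|,w(x))=x_n$ defines a positive $C^1$ function $w$ in
$$
\mathcal O:=\{x_n>-b|x'|^{1+\alpha}\},
$$
which extends continuously by zero to $\partial\mathcal O$. On the axis, $w(te_n)=ct^{\kappa/\beta}$ with $\kappa/\beta<1$.

{\it Step 3. The flux.} From now on, $\rho=|x'|$ and $s=w(x)$. Let $T:=\phi^q$ and
$$
\sigma:=\Big(S\frac{x'}\rho,\ T^{1/p'}\Big),\qquad S:=\min\{\xi,1\}\,T^{1/q'}.
$$
This vector field is locally Lipschitz in $\mathcal O$. Since $w_\rho=-Y_\rho/Y_s\ge0$ and $w_{x_n}=1/Y_s>0$, equation \eqref{5.Y} is exactly \eqref{5.T} for $z=\nabla w$. As $w_\rho=0$ for $\xi\le1$, we get $F(\nabla w)=\sigma\cdot\nabla w-T$. On the other hand, $F(z)\ge\sigma\cdot z-T$ for all $z$. Therefore,
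\begin{equation}\label{5.sub}
F(z)\ge F(\nabla w)+\sigma\cdot(z-\nabla w),\qquad z\in\R^n.
\end{equation}

By \eqref{5.T}, in both regions $\xi<1$ and $\xi>1$ we have $S_sw_\rho+(T^{1/p'})_sw_{x_n}=T_s$. Hence, with partial derivatives taken in the variables $(\rho,s)$,
$$
\divv\sigma=S_\rho+\frac{n-2}\rho S+T_s.
$$
For $\xi<1$, this equals $(n-1-(1+\eb)K)s^{-1/\kappa}\phi^{q-1}>0$. For $\xi>1$, we have $\phi=\kappa(s+\eb\rho^\kappa)/\rho$, so $\phi_s=\kappa/\rho$ and $\phi_\rho\ge-\phi/\rho$. Then
$$
\divv\sigma=\phi^{q-2}\Big((q-1)\phi_\rho+\frac{n-2}\rho\phi+q\phi\phi_s\Big)\ge(n-1-K)\frac{\phi^{q-1}}\rho>0.
$$

{\it Step 4. Comparison.} Let $\Omega\subset\mathcal O$ be a bounded $C^{1,\alpha}$ domain, smooth if $\alpha=1$, which coincides with $\mathcal O$ near the origin. Choose a smooth $g\ge0$ which vanishes near the origin and satisfies $g\ge w$ on $\partial\Omega$. Let $u$ be any minimizer of \eqref{0.min}; minimizers exist by the direct method. Since $F(z)>F(0)$ for $z\ne0$, we have $u\ge0$.

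For $\tau>0$, the function $v:=(w-\tau-u)_+$ belongs to $W^{1,p}_0(\Omega)$. It is supported in the set $\{w\ge\tau\}\cap\bar\Omega$, a compact subset of $\mathcal O$ near which $w$ and $\sigma$ are Lipschitz. By minimality and \eqref{5.sub},
$$
0\le J(u+v)-J(u)\le\int_\Omega\sigma\cdot\nabla v\,dx=-\int_\Omega v\divv\sigma\,dx.
$$
Hence $v=0$ for every $\tau>0$, that is, $u\ge w$. If $u$ were Lipschitz, we would have $u(0)=0$ and $u(te_n)\ge ct^{\kappa/\beta}$ for small $t$, which is impossible.
\end{proof}

\begin{remark}
We do not treat the case of equality in \eqref{0.sharp}. The integrand \eqref{5.F} does not satisfy \eqref{E}, so sharpness is established for case (ii) of Theorem \ref{Th0.main}; we do not claim that the range in case (i) is optimal. The proofs rely on the comparison principle and do not apply to systems.
\end{remark}

\end{document}
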